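\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{definitiontemp}[thm]{Definition}
\newenvironment{defn}{\begin{definitiontemp}\normalfont}{\end{definitiontemp}}
\newenvironment{pf}{\begin{trivlist}\item[\hskip\labelsep{\it Proof.}]}{\hfill\rule{2mm}{2mm}\end{trivlist}}

\newcommand{\SCM}{\operatorname{SCM}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\jump}[1]{\emptyset^{(#1)}}

\title{The Spectra of Computable Models of\\ Uncountably Categorical Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The countable models of a theory that is $\aleph_1$-categorical but not
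$\aleph_0$-categorical form a chain indexed by $\omega+1$. The spectrum problem
asks which subsets of $\omega+1$ can be the set of indices of the computably
presentable models. We solve this problem: a nonempty set is a spectrum if and
only if it equals $\{\sup_s f(i,s):i\in\omega\}$ for some function $f$ computable
from $\jump{\omega+1}$. In particular, a spectrum can be infinite and coinfinite,
and need not be arithmetical. We also prove that the arithmetical sets are
exactly the spectra of theories with quantifier elimination down to $\Sigma_n$
formulas for some $n$. We close with questions about relatively decidable and
strongly minimal theories.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A basic aim of computable model theory is to learn how far the model theory of a
first-order theory controls the algorithmic content of its models. Chubb, Miller,
and Solomon \cite{CMS} showed that, for c.e.\ theories, model completeness is
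exactly what allows a uniform passage from atomic diagrams to elementary
diagrams. Harrison-Trainor and Tan \cite{HT} settled the nonuniform version,
called relative decidability. Here we ask how much freedom remains when no such
passage is assumed, for theories whose countable models are completely
classified.

By Baldwin and Lachlan \cite{BL}, the countable models of a complete theory $T$
that is $\aleph_1$-categorical but not $\aleph_0$-categorical form an elementary
chain $M_0\prec M_1\prec\cdots\prec M_\omega$. The \emph{spectrum of computable
models} of $T$ is
$$\SCM(T)=\{d\leq\omega: M_d\text{ has a computable presentation}\}.$$
The \emph{spectrum problem} (see \cite{KNS,N}) asks which sets arise in this way.
We have two principal results. The spectra are exactly the subsets of $\omega+1$
that are limitwise monotonic relative to $\jump{\omega+1}$ (Theorem
\ref{thm:main}). Those coming from theories with a finite bound on the quantifier
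complexity of their definable sets are exactly the arithmetical sets (Theorem
\ref{thm:arith}).

Harrington \cite{Ha} and Khisamiev \cite{Kh} proved that $\SCM(T)=[0,\omega]$
when $T$ is decidable. Other spectra have been found a few at a time: $\{0\}$ by
Goncharov \cite{G}; $[0,n]$ by Kudaibergenov \cite{Ku}; $[0,\omega)$ and
$[1,\omega]$ by Khoussainov, Nies, and Shore \cite{KNS}; $\{1\}$ by Nies and
$[1,\alpha)$ by Hirschfeldt and Nies (see \cite{N}); $\{\omega\}$ by Hirschfeldt,
Khoussainov, and Semukhin \cite{HKS}; $\{0,\omega\}$ by Andrews \cite{A1};
$\{1,\omega\}$ and $\{0,1,\omega\}$ by Andrews and Lempp (see \cite{AM19}); and
$[0,n]\cup\{\omega\}$ by Andrews and Mermelstein \cite{AM19}. All of these are
finite or cofinite, and we know of no earlier example that is not. In the other
direction, Nies \cite{N} observed that every spectrum is $\Sigma^0_3$ relative to
$\jump{\omega}$. His bound turns out to be exact for sets containing $\omega$,
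but not for the others (Corollary \ref{cor:nies}).

\begin{defn}
A set $S\subseteq\omega+1$ is \emph{$X$-limitwise monotonic} if it is empty or
there is an $X$-computable $f:\omega^2\to\omega$ with
$S=\{\sup_s f(i,s):i\in\omega\}$. The value $\omega$ is allowed as a supremum.
We call $S$ \emph{arithmetical} if $S\cap\omega$ is.
\end{defn}

\begin{defn}
A theory has \emph{bounded quantifier complexity} if, for some $n\geq1$, it has
quantifier elimination down to $\Sigma_n$ formulas. That is, every formula is
equivalent modulo the theory to a finitary $\Sigma_n$ formula.
\end{defn}

Section \ref{sec:basics} contains the upper bounds and a version of Marker's
extension. The main new step is in Section \ref{sec:select}. Given a uniformly
computable list of models of a suitable theory, we change the theory so that the
listed models stay computable and no others do. Section \ref{sec:examples}
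applies this to the successor relation on $\omega$ and obtains all arithmetical
sets. In Section \ref{sec:dimension} we build a strongly minimal theory whose
computable models have dimensions as hard to recognize as possible, and deduce
the full characterization. The theories we produce are almost strongly minimal
and have infinite languages. We do not settle the narrower problems for strongly
minimal theories or for finite languages, which are discussed in Section
\ref{sec:questions}.

All languages are computable. A \emph{presentation} of a countable structure is
an isomorphic copy with domain $\omega$. ``Definable'' means definable without
parameters. From now on, ``$\aleph_1$-categorical'' includes the assumptions that
the theory is complete, has infinite models, and is not $\aleph_0$-categorical.

\section{Basics of Spectra}
\label{sec:basics}

We use the Baldwin--Lachlan theorem \cite{BL} in the following form. For an
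$\aleph_1$-categorical $T$ there are formulas $\varphi(x,\vec y)$ and
$\theta(\vec y)$ and a number $k\in\omega$ such that $\theta$ is realized in
every model and, whenever $M_d\models\theta(\vec c)$, the set
$\varphi(M_d,\vec c)$ is strongly minimal and has dimension $k+d$ over $\vec c$.
In particular, $M_d$ embeds elementarily in $M_{d'}$ just when $d\leq d'$. Our
first result refines Nies's calculation.

\begin{prop}
\label{prop:upper}
If $T$ is $\aleph_1$-categorical, then $\SCM(T)$ is $\jump{\omega+1}$-limitwise
monotonic. If $T$ also has bounded quantifier complexity, then $\SCM(T)$ is
arithmetical.
\end{prop}
\begin{pf}
We may assume that $T$ has a computable model. The oracle $X=\jump{\omega}$
computes the elementary diagram of every computable structure, uniformly, and so
it computes $T$. Hence $X'$ can list indices for all the computable models
$\A_0,\A_1,\ldots$ of $T$ with domain $\omega$. Using $X$, find a realization
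$\vec c_i$ of $\theta$ in $\A_i$. Algebraic dependence over $\vec c_i$ is
$X$-c.e., since it is witnessed by a formula and a bound on its number of
solutions. So $X'$ computes the dimension $g(i,s)$ of
$\varphi(\A_i,\vec c_i)\cap\{0,\ldots,s\}$ over $\vec c_i$. Put
$f(i,s)=\max(0,g(i,s)-k)$. Then $\sup_s f(i,s)=d$ exactly when $\A_i\cong M_d$.

Now let $T$ have quantifier elimination down to $\Sigma_n$ formulas. The
equivalences of $\Pi_n$ formulas with $\Sigma_n$ formulas are expressed by
$\Pi_{n+1}$ sentences, and these suffice to reduce every formula to a $\Sigma_n$
formula. Thus $T$ is axiomatized by its $\Pi_{n+1}$ sentences, which
$X=\jump{n+1}$ can read off from a computable model. It follows that $X$ decides
$T$, that $X$ uniformly computes the elementary diagrams of the computable models
of $T$, and that $X'$ recognizes their indices. The argument above now yields an
arithmetical $f$.
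\end{pf}

For the converse we need ways to alter a theory without altering its chain of
models.

\begin{defn}
A \emph{recoding} of a complete relational theory $T$ is an operation
$M\mapsto M'$ on its models, given by the same formulas in every model, with the
following properties.
\begin{itemize}
\item The universe of $M'$ is the disjoint union of $M$ and finitely many
definable subsets of powers of $M$. Each basic relation of $M'$ is definable in
$M$.
\item These finitely many parts, their coordinate maps into $M$, and the basic
relations of $M$ are all definable in $M'$.
\item All but finitely many basic relations of $M$ remain basic in $M'$.
\end{itemize}
The common theory $T'$ of the structures $M'$ is also called a recoding of $T$.
The defining formulas need not be chosen effectively.
\end{defn}

Up to extensions by definitions, $T'$ is $T$ with finitely many imaginary sorts
added. So every model of $T'$ is isomorphic to some $M'$, and isomorphisms and
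elementary embeddings correspond. If $T$ is $\aleph_1$-categorical, then so is
$T'$, with chain $(M_d')_{d\leq\omega}$. If $T$ is strongly minimal, then $T'$ is
almost strongly minimal. A composition of recodings is, up to isomorphism, a
recoding.

Recodings also preserve bounded quantifier complexity. Once we specify the part
containing each free variable, a formula about $M'$ is equivalent to a formula
about the coordinates in $M$, which may be taken to be $\Sigma_n$. Translating
this back uses only finitely many fixed definitions, so it raises the complexity
by at most a constant.

The next proposition conceals finitely many relations behind quantifiers. The
construction is Marker's \cite{M}, and its use for inverting jumps of
$\aleph_1$-categorical structures is due to Goncharov and Khoussainov \cite{GK}.
We include a proof because we need uniformity, and need infinitely many other
relations to be left alone.

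\begin{prop}
\label{prop:hide}
Let $T$ be a complete theory with infinite models in a relational language
$L\sqcup H$, with $H$ finite, and let $k\in\omega$. There is a recoding
$M\mapsto M'$ with the following properties.
\begin{enumerate}
\item Its language is $L$ together with finitely many new symbols. One of these
names $M$, and the symbols of $L$ keep their interpretations.
\item From a presentation of a model $M$ whose $L$-reduct is computable and whose
$H$-relations are $\jump{k}$-computable, we obtain a computable presentation of
$M'$, uniformly in the indices.
\end{enumerate}
\end{prop}
\begin{pf}
For $k=0$, just name the universe. We reduce the case $k+1$ to the case $k$. For
each $R\in H$, of arity $r$, adjoin the sets
$$W=R^M\sqcup M,\qquad V=(W\times M^r)-\{(\vec a,\vec a):\vec a\in R^M\}.$$
Add unary symbols for $M$, $W$, and $V$ to $L$. In $H$, replace $R$ by the graphs
of the map $\iota$ from $M$ onto the second summand of $W$ and of the $r+1$
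projections of $V$. An element $w\in W-\iota(M)$ represents the unique $\vec a$
such that no element of $V$ projects to $(w,\vec a)$, and $R^M$ is the set of
tuples so represented. Hence this is a recoding.

Suppose $M$ has domain $\omega$ and $R^M$ is $X'$-computable, where $X=\jump{k}$.
Take an $X$-computable approximation $(R_t)$ to $R^M$. Let $J$ be the set of
pairs $(\vec a,s)$ such that $s$ is least with $\vec a\in R_t$ for all $t\geq s$.
Then $J$ projects bijectively onto $R^M$, and its complement in
$\omega^r\times\omega$ is infinite and $X$-c.e. Present $W$ on
$\omega^r\times\omega$, with $J$ as the first summand and with $\iota$ an
injective $X$-computable enumeration of the complement. Present $V$ on a copy of
$\omega$, through an injective $X$-computable enumeration of the infinite
$X$-c.e.\ set
$$\{((\vec b,s),\vec a):(\vec b,s)\notin J\text{ or }\vec b\neq\vec a\}.$$
The new $L$-reduct is computable and the new $H$-relations are $X$-computable,
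uniformly. Now apply the inductive hypothesis.
\end{pf}

\section{Selecting the Computable Models}
\label{sec:select}

Say that a theory \emph{has constants} if its language contains a computable
sequence of unary symbols $U_n$ that define distinct singletons $\{c_n\}$.

\begin{thm}
\label{thm:select}
Let $T$ be an $\aleph_1$-categorical theory with constants, in a relational
language $L$ of bounded arity. Let $(\A_i)_{i\in\omega}$ be a uniformly
computable sequence of models of $T$ with domain $\omega$, and say
$\A_i\cong M_{d_i}$. Then some recoding $T'$ of $T$ has
$\SCM(T')=\{d_i:i\in\omega\}$.
\end{thm}

We first describe the idea. For each program $e$ we attach a component to the
models of $T$. The component grows only when the structure built by program $e$
catches up with it. If the program falls behind for good, then the component is
finite and the program has the wrong theory. Otherwise the component contains a
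copy of the whole model, and the way it grew forces that copy to be one of the
$\A_i$. Either way the component is definable in the original model, so
categoricity is preserved. Proposition \ref{prop:hide} conceals the maps that
witness this. The use of labels that are first private and later shared is
familiar from work on computable categoricity, such as \cite{DKL}.

\begin{pf}
Let $r\geq2$ bound the arities in $L$.

\medskip\noindent\textbf{Step 1: finite approximations.}
Let $\Lambda$ be the language with a binary symbol $\sim$, a unary symbol $Z$,
symbols $R^+$ and $R^-$ of the same arity as $R$ for each $R\in L$, and unary
\emph{labels} $P_{t,i,a}$ for $i,a\leq t$. Let $\Lambda_s$ be the finite
sublanguage containing $\sim$, $Z$, the symbols $R^\pm$ for the first $s$ members
of $L$, and the labels with $t\leq s$. In the $\Lambda$-structures defined next,
$\sim$ is an equivalence relation and no symbol holds of a tuple meeting two
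classes. A \emph{fact} is a true instance $Q(\vec x)$ of a symbol $Q$.

For an $L$-structure $M$, the structure $\Phi(M)$ has two classes, each a copy of
the set $M$. On the first, $Z$ is empty, $R^+$ is $R^M$, $R^-$ is its complement,
and every label holds everywhere. On the second, called the \emph{dump}, every
symbol holds of every tuple.

We also define a computable sequence of finite $\Lambda$-structures $K_s$. In
$K_s$, all symbols outside $\Lambda_s$ are empty. Its classes are the
\emph{pieces} $\{i\}\times\{0,\ldots,s\}$, for $i\leq s$, and a dump. The dump
has one element if $s=0$ and $|K_{s-1}|$ elements otherwise, and every symbol of
$\Lambda_s$ holds of every tuple from it. On piece $i$:
\begin{itemize}
\item $Z$ is empty, and the symbols $R^+,R^-\in\Lambda_s$ copy $R^{\A_i}$ and its
complement;
\item every label $P_{t,j,b}$ with $t\leq s-2$ holds everywhere;
\item for $t\in\{s-1,s\}$, the label $P_{t,j,b}$ holds of $(i,a)$ just when
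$(i,a)=(j,b)$.
\end{itemize}

An \emph{arrow} is an injection $h:K_s\to K_{s+1}$ that preserves facts. An arrow
sends the dump into the dump, because of $Z$. It sends each piece into a single
class, because of $\sim$. If piece $i$ is not sent into the dump, then the labels
$P_{s,i,a}$ force $h(i,a)=(i,a)$ for all $a\leq s$, and we say that $h$
\emph{keeps} the piece. Conversely, any injection that keeps some pieces and
sends everything else into the dump is an arrow.

Consider the direct limit of any sequence of arrows $h_s:K_s\to K_{s+1}$, in
which a fact holds if it holds at some stage. The points that reach a dump form
an infinite class on which everything holds. Every other point lies in a piece
that is kept by all but finitely many $h_s$. Each such piece $i$ contributes
exactly one class, isomorphic to the first class of $\Phi(\A_i)$. We draw two
conclusions.
\begin{enumerate}
\item[(A)] If a direct limit along arrows is isomorphic to $\Phi(M)$, then
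$M\cong\A_i$ for some $i$.
\item[(B)] Choose, computably, arrows $h^i_s$ that keep piece $i$ when $i\leq s$
and keep no other piece. The dumps are large enough for this. The direct limit
along $(h^i_s)_{s\in\omega}$ is isomorphic to $\Phi(\A_i)$.
\end{enumerate}

\noindent\textbf{Step 2: the outcomes.}
Let $L^*$ consist of $L$, unary symbols $D$ and $B_e$ ($e\in\omega$), and an
$(l+1)$-ary symbol $Q_e$ for each $e$ and each $l$-ary $Q\in\Lambda$. Given an
$L^*$-structure $N$, let $N[e]$ be the $\Lambda$-structure with universe $B_e^N$
in which $Q(\vec x)$ holds just when $N\models\exists w\,Q_e(w,\vec x)$.

Let $N_e$ be the $L^*$-structure on $\omega$ whose facts are enumerated by
program $e$, and let $N_{e,t}$ have only the finitely many facts enumerated in
$t$ steps. For fixed $e$, put $t_{-1}=0$ and let $t_s$ be the least $t>t_{s-1}$
with $N_{e,t}[e]\cong K_s$. Let $\lambda(e)$ be the least $s$ for which $t_s$
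does not exist, or $\infty$ if all of them exist. The function $\lambda$ is
$\emptyset''$-computable. For $M\models T$, define
$$\Phi_e(M)=\begin{cases}K_{\lambda(e)}&\text{if }\lambda(e)<\infty,\\
\Phi(M)&\text{if }\lambda(e)=\infty.\end{cases}$$
We claim:
\begin{enumerate}
\item[(C)] If $N_e[e]\cong\Phi_e(M)$, then $M\cong\A_i$ for some $i$.
\end{enumerate}
Suppose first that $\lambda(e)=s<\infty$. Then $N_e[e]\cong K_s$ has finitely
many points and facts, so $N_{e,t}[e]\cong K_s$ for all large $t$. But then $t_s$
exists, a contradiction. Hence $\lambda(e)=\infty$, and $N_e[e]$ is the
increasing union of the structures $N_{e,t_s}[e]\cong K_s$. The inclusions induce
arrows, so (A) applies.

\medskip\noindent\textbf{Step 3: the theory.}
Regard $\Phi_e(M)$ as a structure on a definable subset of $M^2$. In the infinite
case use $\{c_0,c_1\}\times M$, with dump $\{c_1\}\times M$. In the finite case
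use $\{c_0\}\times\{c_n:n<|K_{\lambda(e)}|\}$. Each relation of $\Phi_e(M)$ is
then definable in $M$, by a formula that does not depend on $M$.

Assign distinct positive integers $n(e)$ and $n(e,Q)$, computably, to the numbers
$e$ and the pairs $(e,Q)$ with $Q\in\Lambda$. Let $Y=M^{2r+1}$. We code a point
$x$ and a fact $Q(x_1,\ldots,x_l)$ of $\Phi_e(M)$ by the elements
$$(c_{n(e)},x,c_0,\ldots,c_0)\quad\text{and}\quad
(c_{n(e,Q)},x_1,\ldots,x_l,c_0,\ldots,c_0)$$
of $Y$, padding with as many copies of $c_0$ as needed. Infinitely many elements
of $Y$ are not codes, including all those that begin with $c_0$.

Let $M^*$ have universe $M\sqcup Y$. The symbols of $L$ keep their
interpretations, and $D$ names $M$. The symbol $B_e$ names the set of codes of
points of $\Phi_e(M)$. The symbol $Q_e$ relates the code of each fact $Q(\vec x)$
of $\Phi_e(M)$ to the codes of the points $\vec x$. Finally, a finite set $H$ of
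further symbols names the graphs of the coordinate maps $Y\to M$. Then
$M\mapsto M^*$ is a recoding, and $M^*[e]\cong\Phi_e(M)$ for every $e$. Apply
Proposition \ref{prop:hide} to the language $L^*\sqcup H$, with $k=2$. Let
$M\mapsto M'$ be the composite recoding, and $T'$ its theory.

Suppose that $M'$ has a computable presentation. By Proposition
\ref{prop:hide}(1), so does the $L^*$-reduct of $M^*$. This presentation is $N_e$
for some $e$, and therefore $N_e[e]\cong\Phi_e(M)$. By (C), $M\cong\A_i$ for some
$i$. Thus $\SCM(T')\subseteq\{d_i:i\in\omega\}$.

\medskip\noindent\textbf{Step 4: the presentations.}
Fix $i$. For each $e$, enumerate a $\Lambda$-structure $C_e$ as follows. Start
with a copy of $K_0$. Whenever the next number $t_s$ for $e$ is found, extend the
current copy of $K_s$ to a copy of $K_{s+1}$ along $h^i_s$. By (B),
$C_e\cong\Phi_e(\A_i)$.

Moreover, $\emptyset''$ computes such isomorphisms, uniformly in $e$. It first
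finds $\lambda(e)$, and the finite case is then immediate. In the infinite case,
send the point that first appears in position $(i,a)$ to $(c_0,a)$. Send the
remaining points, in order of appearance, to $(c_1,0),(c_1,1),\ldots$.

Let $\widetilde Y$ be the disjoint union of the points of all the $C_e$, the
facts of all the $C_e$, and an infinite computable set of spare elements.
Identify it with a copy of $\omega$ through an injective computable enumeration.
On $\A_i\sqcup\widetilde Y$, let $D$ name $\A_i$, let $B_e$ name the points of
$C_e$, and let $Q_e(w,\vec x)$ hold when $w$ is the fact $Q(\vec x)$ of $C_e$.
This $L^*$-structure is computable, because the enumeration tells us what each
element of $\widetilde Y$ is.

The isomorphisms above map the points and facts in $\widetilde Y$ bijectively
onto the codes in $Y=\A_i^{2r+1}$. The elements of $Y$ that are not codes form an
infinite $\emptyset''$-computable set, which we match with the spare elements.
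Pull back the coordinate maps along the resulting $\emptyset''$-computable
bijection $\widetilde Y\to Y$. We obtain a presentation of $\A_i^*$ whose
$L^*$-reduct is computable and whose $H$-relations are $\emptyset''$-computable.
By Proposition \ref{prop:hide}(2), $\A_i'$ has a computable presentation, so
$d_i\in\SCM(T')$.
\end{pf}

\section{Examples}
\label{sec:examples}

The empty set is a spectrum. Take a pure infinite set with constants, and add
unary predicates of which the $n$th is full or empty according to whether $n$
lies in a fixed noncomputable set. This theory is strongly minimal and has
quantifier elimination, and it has no computable model.

Next let $T_1$ be the theory of $\omega$ with the successor relation and the
predicates $U_n=\{n\}$. It is strongly minimal and model complete, and $M_d$
consists of the standard part together with $d$ copies of $\mathbb Z$. Applying
Theorem \ref{thm:select} directly to $T_1$ shows that $\{2\}$, $[2,\omega]$, and
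the set of primes are all spectra. Concealing the successor relation first gives
every arithmetical set.

\begin{thm}
\label{thm:arith}
For $S\subseteq\omega+1$, the following are equivalent.
\begin{enumerate}
\item $S$ is arithmetical.
\item $S=\SCM(T)$ for some $\aleph_1$-categorical theory $T$ of bounded
quantifier complexity.
\item $S$ is empty or is the spectrum of a recoding of $T_1$.
\end{enumerate}
\end{thm}
\begin{pf}
Recodings preserve bounded quantifier complexity, and the empty set was treated
above, so (3) implies (2). Proposition \ref{prop:upper} shows that (2) implies
(1).

Suppose that $S\neq\emptyset$ and $S\cap\omega\leq_T\jump{k}$. Let $T_1'$ be
given by Proposition \ref{prop:hide}, with $H$ consisting of the successor
relation. If $S\neq\{0\}$, list $S-\{0\}$ as a $\jump{k}$-computable sequence
$(d_i)$, allowing repetitions and using a special symbol for $\omega$. Present
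$M_{d_i}$ with $c_n=2n$ and with the $d_i$ copies of $\mathbb Z$ on the odd
numbers. The $U_n$ are then computable and the successor relation is
$\jump{k}$-computable, uniformly in $i$. So the $M_{d_i}'$ have uniformly
computable presentations. Also $M_0'$ has a computable presentation, which we
include if $0\in S$. In every case we have a uniformly computable sequence of
models of $T_1'$ whose set of indices in the chain is $S$. Theorem
\ref{thm:select} gives (3).
\end{pf}

\section{Concealing the Dimension}
\label{sec:dimension}

To go beyond the arithmetical sets, we need a theory in which the reason for an
element being algebraic can lie behind arbitrarily many quantifiers. We obtain
one by Hrushovski's amalgamation method \cite{Hr}. It has ternary relations
$R_0,R_1,\ldots$, and $R_{j+1}$ is defined from $R_j$ by the absence of a certain
configuration. The device of making a relation definable by letting it affect
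Hrushovski's bounds is due to Andrews \cite{A2,A3}. Propositions
\ref{prop:count}--\ref{prop:sm} adapt Hrushovski's arguments. We give them in
full because the effective construction depends on the details.

Consider structures with unary symbols $U_n$ and ternary symbols $R_j$
($n,j\in\omega$), in which each $R_j$ is symmetric and holds only of distinct
elements. An \emph{edge} is a symbol together with a one- or three-element set
satisfying it. An $R_j$-edge has \emph{depth} $j$, and a $U_n$-edge has depth
$0$. Subsets carry the induced structure. For $Y\subseteq N$ and finite
$X\subseteq N-Y$, put
$$\delta(X/Y)=|X|-\#\{\text{edges contained in }X\cup Y\text{ that meet }X\},$$
and $\delta(X)=\delta(X/\emptyset)$. Write $Y\leq N$, and call $Y$ \emph{strong}
in $N$, if $\delta(X/Y)\geq0$ for all such $X$.

For disjoint sets we have $\delta(X\cup X'/Y)=\delta(X/Y)+\delta(X'/Y\cup X)$,
and $\delta(X/Y)$ cannot increase as $Y$ grows. It follows that $\leq$ is
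transitive, and that $Y\cup X\leq N$ whenever $Y\leq N$ and $\delta(X/Y)=0$. If
$\emptyset\leq N$, then every finite subset lies in a finite strong one: take a
finite superset with least $\delta$.

A nonempty finite set $P$ is \emph{primitive} over $Y$ if $\delta(P/Y)=0$ and
$\delta(X/Y)>0$ for all nonempty $X\subsetneq P$. A \emph{form} is a finite
structure $F\sqcup G$ in which $G$ is primitive over $F$, every edge meets $G$,
and every point of $F$ lies on an edge. Thus a form has exactly $|G|$ edges. The
\emph{$j$-triangle} is the form with $F=\{x,y,z\}$, $G=\{u,v,w\}$, and the
$R_j$-edges $\{x,u,v\}$, $\{y,v,w\}$, $\{z,w,u\}$.

A \emph{copy} of a form in $N$ is an injection into $N$ that takes edges to edges
with the same symbol. Its image may carry further edges. A \emph{family} is a
finite set of copies of one form that agree on $F$ and have pairwise disjoint
images of $G$. We denote it by $(F;G_1,\ldots,G_m)$, identifying the \emph{base}
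$F$ with its image. Different members of a family use different edges.

\begin{defn}
The \emph{bound} of a family in $N$ is $3|F|+1$, with one exception: for
$j$-triangles whose base is an $R_{j+1}$-edge of $N$, the bound is $9$ rather
than $10$. A family is \emph{excessive} if it has more members than its bound.
Let $\C$ be the class of structures $N$ with $\emptyset\leq N$ and no excessive
family, and let $\K$ be the class of its finite members.
\end{defn}

Every bound is at least $|F|+1$, and at least $|F|+3$ when $F\neq\emptyset$. The
class $\C$ is universally axiomatizable. Members of $\K$ have finitely many
edges, and membership in $\K$ is decidable from a list of the points and edges.

\begin{prop}
\label{prop:count}
Let $Y\leq N$, and let $(F;G_1,\ldots,G_m)$ be a family in $N$.
\begin{enumerate}
\item There are at most $|F-Y|$ indices $i$ such that $G_i$ meets $Y$ and
$F\cup G_i\not\subseteq Y$.
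\item If $Y\in\C$ and the family is excessive, then some $G_i$ is disjoint from
$Y$.
\end{enumerate}
\end{prop}
\begin{pf}
Let $I$ be the set of indices in (1). We claim that for $i\in I$, the $i$th copy
has at least $|G_i-Y|+1$ edges not contained in $Y$. If $G_i\subseteq Y$, take an
edge through a point of $F-Y$. Otherwise $G_i\cap Y$ is a nonempty proper subset
of $G_i$. So fewer than $|G_i\cap Y|$ of the $|G_i|$ edges of the copy lie within
$F\cup(G_i\cap Y)$, and the rest meet $G_i-Y$. This proves the claim. Taking
$X=(F\cup\bigcup_{i\in I}G_i)-Y$, we get $0\leq\delta(X/Y)\leq|F-Y|-|I|$.

For (2), suppose that every $G_i$ meets $Y$. If $F\subseteq Y$, then (1) puts the
whole family inside $Y$. If not, then (1) gives $m\leq|F|$. In neither case is
the family excessive.
\end{pf}

To \emph{attach} a form to $M\in\C$, along an injection of its base into $M$, is
to add a copy of it on a set $P$ of new points, with no other new edges. Then $P$
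is primitive over $M$, and $\emptyset\leq M\leq M\cup P$. We record what an
excessive family $(F';G_1,\ldots,G_m)$ in $M\cup P$ must look like.
\begin{enumerate}
\item[$(*)$] Some $G_i$ is contained in $P$. If $F'\subseteq M$, then $G_i=P$,
and the family consists of copies of the attached form over the base of the
attachment.
\end{enumerate}
The first assertion is Proposition \ref{prop:count}(2). If $F'\subseteq M$, then
the edges of the $i$th copy give $\delta(G_i/M)\leq0$. So $G_i=P$ by primitivity,
and these $|P|$ edges are exactly the attached ones.

Call $M\in\C$ \emph{full} if no attachment to $M$ lies in $\C$. Full structures
exist: start from $\emptyset$ and attach forms for as long as possible.

\begin{prop}
\label{prop:full}
The full structures form an elementary class. If $M$ is full, then:
\begin{enumerate}
\item the $U_n$ define distinct singletons, so $M$ is infinite;
\item a three-element set is an $R_{j+1}$-edge if and only if it is not the base
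of a family of ten $j$-triangles;
\item if $A\leq M$ is finite and $B=A\cup P\in\K$, with $P$ primitive over $A$,
then $B$ is isomorphic over $A$ to a strong subset of $M$.
\end{enumerate}
\end{prop}
\begin{pf}
Fix a form to be attached. By $(*)$, an excessive family in $M\cup P$ has a
member that uses only attached edges. This leaves finitely many possibilities for
its form, and we need only consider families exceeding their bound by one. So the
existence of such a family is a first-order condition on the base in $M$. Hence
fullness is elementary.

For (1), attach a single point carrying a $U_n$-edge. An excessive family must
appear. One of its members is the new point, so its base lies in $M$, and $(*)$
shows that $M$ already has a point in $U_n$. The bound for this form is $1$, so
the point is unique. A point on two unary edges would have negative $\delta$.

In (2), the forward direction follows from the bound $9$. Suppose that $F$ is not
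an $R_{j+1}$-edge. Attach a $j$-triangle $P$ to it and take an excessive family,
with base $F'$. If $F'$ met $P$, the family would have at least $|F'|+4$ members.
By Proposition \ref{prop:count}(1) at most $|F'|$ of them would meet $M$, leaving
four disjoint nonempty subsets of the three-element set $P$. So $F'\subseteq M$.
By $(*)$, the family consists of $P$ and at least ten $j$-triangles over $F$
in $M$.

For (3), the edges of $B$ that meet $P$ make up a form with base in $A$. Attach
it to $M$. Then $B\leq M\cup P$, because $A\leq M$. Take an excessive family,
with base $F'$. By Proposition \ref{prop:count}(2) applied to $B$, some member
$G_l$ lies in $M-A$. Every point of $F'$ shares an edge with a point of $G_l$,
and no edge meets both $P$ and $M-A$, so $F'\subseteq M$. By $(*)$, $G_l$ is a
copy of the attached form over the same base. Since $\delta(G_l/A)\geq0$, no
further edge of $A\cup G_l$ meets $G_l$. Hence $A\cup G_l\cong B$ over $A$, and
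$\delta(G_l/A)=0$ makes this set strong.
\end{pf}

\begin{prop}
\label{prop:sm}
The theory of full structures is complete and strongly minimal. A finite strong
subset $A$ of a model has dimension $\delta(A)$.
\end{prop}
\begin{pf}
Any extension $A\leq B$ in $\K$ is a chain of strong subsets of $B$ in which each
step is either primitive or \emph{free}, meaning that it adds one point and no
edges. Indeed, if some nonempty $X\subseteq B-A$ has $\delta(X/A)=0$, then a
minimal such $X$ is a primitive first step. Otherwise any point of $B-A$ is a
free first step. Primitive steps preserve $\delta$, and free steps raise it
by $1$.

Let $M$ be full, let $A\leq M$ be finite, and let $P\subseteq M$ be primitive
over $A$. Consider the copies $G\subseteq M-A$ of the form of $P$, over the same
base. Each has $\delta(G/A)=0$, so $A\cup G\leq M$. By Proposition
\ref{prop:count}(1), any two such sets $G$ are equal or disjoint. Hence there are
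finitely many, and $P\subseteq\acl(A)$. By induction on steps, every
$X\subseteq M-A$ with $\delta(X/A)=0$ lies in $\acl(A)$. Consequently, if
$b\notin\acl(A)$, then $\delta(X/A)\geq1$ whenever $b\in X$. So $A\cup\{b\}$ is a
free step and is strong in $M$.

If $M$ is $\omega$-saturated, such a $b$ exists. Together with Proposition
\ref{prop:full}(3), this shows that every extension $A\leq B$ in $\K$ is realized
by a strong subset of $M$. So the isomorphisms between finite strong subsets of
two $\omega$-saturated full structures form a back-and-forth system, which
contains the empty map. The theory is therefore complete, and these isomorphisms
are elementary. In particular, all points that make a strong free step over $A$
have the same type over $A$, and this is the only nonalgebraic $1$-type over $A$.
This proves strong minimality. It also shows that strong free steps raise the
dimension by $1$, while primitive steps preserve it. Strong subsets remain strong
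in elementary extensions, so the last assertion holds in every model.
\end{pf}

Let $T_0$ be the reduct of this theory to the language
$\{R_0\}\cup\{U_n:n\in\omega\}$. By Proposition \ref{prop:full}(2), all the $R_j$
are definable in $T_0$, so passing to the reduct does not change dimensions. Thus
$T_0$ is a strongly minimal theory with constants, in a language of bounded
arity. Its model $M_d$ has dimension $d$, since $\acl(\emptyset)$ is infinite.

We now build computable models of $T_0$. For $p\in\K$ and $\beta\leq\omega$, let
$p|\beta$ be $p$ with all edges of depth greater than $\beta$ deleted. Write
$p\leq_\beta q$ if $p|\beta$ is a strong induced substructure of $q|\beta$. These
relations are uniformly decidable, reflexive, and transitive. They become weaker
as $\beta$ decreases, and $\leq_\omega$ is $\leq$. The next proposition lets us
retract deep edges while keeping the shallow ones.

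\begin{prop}
\label{prop:retract}
If $p,q\in\K$ and $p\leq_{n+1}q$, then there is $r\in\K$ with $p\leq r$ and
$r|n=q|n$.
\end{prop}
\begin{pf}
Give $r$ the universe of $q$, the edges of $p$, and the edges of $q|n$. Then
$r|n=q|n$, and $p$ is an induced substructure of $r$. The value $\delta(X/p)$ is
the same in $r$ as in $q|n$, so $\emptyset\leq p\leq r$.

Suppose that $r$ has an excessive family. By Proposition \ref{prop:count}(2), one
of its sets $G_i$ misses $p$. All edges of that copy have depth at most $n$, so
the same is true of the form, and the whole family lies in $q$. If its bound in
$r$ is the exceptional one, this is due to an edge of depth at most $n+1$. Every
such edge of $r$ is an edge of $q$, since $p\leq_{n+1}q$. So the family is
excessive in $q$, which is impossible.
\end{pf}

We use the following case of Ash's metatheorem \cite[Theorem 14.1]{AK}. It is the
case $\alpha=\omega+1$, in which $\Delta^0_\alpha$ means computable from
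$\jump{\omega+1}$.

\begin{thm}[Ash]
\label{thm:ash}
Let $\mathcal L$ and $\mathcal U$ be c.e.\ sets, and let $\ell_0\in\mathcal L$.
Let $\mathcal P$ be a c.e.\ tree of finite alternating sequences
$\ell_0u_1\ell_1u_2\cdots$, with $\ell_s\in\mathcal L$ and $u_s\in\mathcal U$.
Let $\Diag$ be a computable map from $\mathcal L$ to finite subsets of $\omega$.
Let $\leq_\beta$ ($\beta\leq\omega$) be uniformly c.e., reflexive, transitive
relations on $\mathcal L$. Assume:
\begin{enumerate}
\item $p\leq_\gamma q$ implies $p\leq_\beta q$ for $\beta<\gamma$, and
$p\leq_0q$ implies $\Diag(p)\subseteq\Diag(q)$;
\item if $\sigma u\in\mathcal P$, where $\sigma$ ends in $p_0$, and
$$p_0\leq_{\beta_0}p_1\leq_{\beta_1}\cdots\leq_{\beta_{k-1}}p_k,
\qquad\omega\geq\beta_0>\cdots>\beta_k,$$
then there is $r$ with $\sigma ur\in\mathcal P$ and $p_j\leq_{\beta_j}r$ for all
$j\leq k$.
\end{enumerate}
Let $g$ be a $\jump{\omega+1}$-computable function such that
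$\sigma g(\sigma)\in\mathcal P$ for every $\sigma\in\mathcal P$ of odd length.
Then $\mathcal P$ has an infinite path $\ell_0u_1\ell_1\cdots$ such that
$u_{s+1}=g(\ell_0u_1\cdots\ell_s)$ for all $s$ and $\bigcup_s\Diag(\ell_s)$ is
c.e. A c.e.\ index can be computed from an index for $g$.
\end{thm}

\begin{thm}
\label{thm:dimension}
For every $\jump{\omega+1}$-computable $f:\omega^2\to\omega$, there is a
uniformly computable sequence $(\A_i)$ of models of $T_0$ with domain $\omega$
such that $\A_i$ has dimension $\sup_sf(i,s)$.
\end{thm}
\begin{pf}
Let $\mathcal L$ consist of the members of $\K$ whose universes are initial
segments of $\omega$, with the relations $\leq_\beta$ defined above. Let $\ell_0$
be empty, and let $\mathcal U=\omega$. Let $\Diag(p)$ code the atomic and negated
atomic statements true in $p$ that involve $R_0$ or some $U_n$ with $n<|p|$. Then
condition (1) of Theorem \ref{thm:ash} holds.

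A \emph{task} is a form together with an injection of its base into $\omega$. Fix
a computable list in which every task occurs infinitely often. Say that $p$
\emph{meets} a task if the base is not contained in $p$, or if attaching the form
to $p$ gives a structure outside $\K$. Let $\mathcal P$ consist of the
alternating sequences with $u_1\leq u_2\leq\cdots$ in which every term $\ell_s$
with $s\geq1$ satisfies
$$\ell_{s-1}\leq\ell_s,\qquad\delta(\ell_s)=u_s,\qquad
\ell_s\text{ meets the $s$th task}.$$

To verify condition (2), take $\sigma u$ and $p_0,\ldots,p_k$ as there, and note
that $\delta(p_0)\leq u$. By downward induction on $j$, we find
$r_j\in\mathcal L$ with $p_j\leq r_j$ and $p_l\leq_{\beta_l}r_j$ for all
$l\geq j$. Put $r_k=p_k$. Given $r_{j+1}$, let $n=\beta_{j+1}$, which is finite.
From $p_j\leq_{\beta_j}p_{j+1}\leq r_{j+1}$ we get $p_j\leq_{n+1}r_{j+1}$.
Proposition \ref{prop:retract} gives $r_j$ with $p_j\leq r_j$ and
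$r_j|n=r_{j+1}|n$, as required.

Starting with $r=r_0$, we make changes of three kinds. Each keeps $r$ in
$\mathcal L$ and preserves both $p_0\leq r$ and $p_j\leq_{\beta_j}r$ for
$j\geq1$.

First add $u+3$ points and no edges. Now $|r|\geq3$ and $\delta(r)\geq u$.

Second, as long as $\delta(r)>u$, lower $\delta(r)$ by $1$ as follows. Choose a
maximal $X\subseteq r-p_0$ with $\delta(X/p_0)=0$, and put $Y=p_0\cup X$. Then
$Y\neq r$, since $\delta(Y)\leq u$. By maximality, $\delta(X'/Y)\geq1$ for all
nonempty $X'\subseteq r-Y$. Choose $m\geq1$ greater than
$\beta_1,\ldots,\beta_k$ and so large that $r$ has no edge of depth $m-1$ or $m$.
Add one $R_m$-edge that is not contained in $Y$. Then $Y$ remains strong in $r$,
and hence so does $p_0$. The structures $r|\beta_j$ for $j\geq1$ are unchanged.
No family becomes excessive: a family whose form uses $R_m$ has at most one
member, and there are no $(m-1)$-triangles whose bound could drop.

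Third, if the base of the current task lies in $r$, attach its form repeatedly
for as long as the result stays in $\K$. The bound ensures that this stops. Each
attachment is a strong extension and preserves $\delta$. The final $r$ satisfies
condition (2).

For each $i$, apply Theorem \ref{thm:ash} with
$g(\ell_0u_1\cdots\ell_s)=\max(u_s,f(i,s))$, where $u_0=0$. Let $N$ be the union
of the resulting chain $(\ell_s)$. Then $N\in\C$, and every $\ell_s$ is strong in
$N$. Each task with base in $N$ is met by some $\ell_s$ containing that base. The
excessive family created by attaching its form to $\ell_s$ is also created by
attaching it to $N$. So $N$ is full. In particular it is infinite, and its domain
is $\omega$. By Proposition \ref{prop:sm}, its dimension is
$\sup_s\delta(\ell_s)=\sup_sf(i,s)$.

Let $\A_i$ be the reduct of $N$ to the language of $T_0$. The c.e.\ set
$\bigcup_s\Diag(\ell_s)$ lists all the true and all the false instances of its
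basic relations. Hence $\A_i$ is computable, uniformly in $i$.
\end{pf}

We can now characterize the spectra.

\begin{thm}
\label{thm:main}
For $S\subseteq\omega+1$, the following are equivalent.
\begin{enumerate}
\item $S=\SCM(T)$ for some $\aleph_1$-categorical theory $T$.
\item $S=\SCM(T)$ for some such $T$ that is almost strongly minimal.
\item $S$ is $\jump{\omega+1}$-limitwise monotonic.
\end{enumerate}
Moreover, every nonempty spectrum is the spectrum of a recoding of the single
theory $T_0$.
\end{thm}
\begin{pf}
Clearly (2) implies (1), and (1) implies (3) by Proposition \ref{prop:upper}.
Assume (3). The empty set was treated in Section \ref{sec:examples}. Otherwise,
Theorem \ref{thm:dimension} gives a uniformly computable sequence of models of
$T_0$ whose set of dimensions is $S$. Theorem \ref{thm:select} then gives a
recoding of $T_0$ with spectrum $S$. It is almost strongly minimal because $T_0$
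is strongly minimal.
\end{pf}

\begin{cor}
\label{cor:nies}
Let $A$ range over subsets of $\omega$.
\begin{enumerate}
\item $A\cup\{\omega\}$ is a spectrum if and only if $A$ is $\Sigma^0_3$ relative
to $\jump{\omega}$.
\item If $A$ is $\Sigma^0_2$ relative to $\jump{\omega}$, then $A$ is a spectrum.
In particular, the set of G\"odel numbers of true sentences of arithmetic is a
spectrum.
\item For some $A$, the set $A\cup\{\omega\}$ is a spectrum but $A$ is not.
\end{enumerate}
\end{cor}
\begin{pf}
Let $X=\jump{\omega+1}$. The condition in (1) says that $A$ is $\Sigma^0_2$
relative to $X$. It is necessary, because the finite values of $\sup_sf(i,s)$ are
the numbers $n$ satisfying
$\exists i\,\exists s\,\forall t\,[f(i,s)=n\geq f(i,t)]$. Conversely, suppose
that $n\in A$ just when $\exists x\,\forall y\,\rho(n,x,y)$, where $\rho$ is
$X$-computable. Let $f(\langle n,x\rangle+1,s)$ be $n$ if $\rho(n,x,y)$ holds for
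all $y\leq s$, and $s$ otherwise. Let $f(0,s)=s$. The set of suprema is
$A\cup\{\omega\}$.

In (2), $A$ is $X$-c.e., so it is empty or is the range of an $X$-computable
function. For (3), Khoussainov, Nies, and Shore \cite{KNS} constructed a
$\Delta^0_2$ subset of $\omega$ that is not limitwise monotonic. Relativize their
construction to $X$, and apply (1) and Theorem \ref{thm:main}.
\end{pf}

\section{Relative Decidability and Strong Minimality}
\label{sec:questions}

It remains to ask which spectra occur in narrower classes of theories. Following
\cite{CMS,HT}, call $T$ \emph{relatively decidable} if the elementary diagram of
each model with domain $\omega$ is computable from its atomic diagram together
with $T$. For complete $T$, Harrison-Trainor and Tan \cite{HT} proved that this
holds just when $T\cup\{\theta(\vec c)\}$ is model complete for some formula
$\theta$ consistent with $T$. Every formula is then equivalent modulo $T$ to one
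of the form $\exists\vec y\,(\theta(\vec y)\wedge\psi(\vec x,\vec y))$, with
$\psi$ existential, so $T$ has bounded quantifier complexity. By Theorem
\ref{thm:arith}, a relatively decidable $\aleph_1$-categorical theory therefore
has an arithmetical spectrum. Our constructions give no converse, since they
depend on concealing relations behind quantifiers.

\begin{question}
Must the spectrum of a relatively decidable $\aleph_1$-categorical theory be
finite or cofinite?
\end{question}

The proof of Theorem \ref{thm:select} needs room for infinitely many disjoint
infinite definable sets, and it uses infinitely many symbols to name them. So it
yields neither strongly minimal theories nor finite languages. When both
restrictions are imposed, together with assumptions on the geometry, very few
spectra are possible \cite{AMe,AM21}.

\begin{question}
Does Theorem \ref{thm:main} remain true for strongly minimal theories? Does it
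remain true for $\aleph_1$-categorical theories in finite languages?
\end{question}

\end{document}
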